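\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcounter{paraga}[section]
\renewcommand{\theparaga}{{\bf\arabic{paraga}.}}
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\theparaga\ }}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\medskip}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\Diff{\mathrm{Diff}}
\def\Id{\mathrm{Id}}
\def\osc{\mathrm{osc}}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\fm{\mathfrak m}

\begin{document}

\title{\LARGE{\textbf{A characterisation of persistent invariant submanifolds}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
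\maketitle

\begin{abstract}
For every integer $r\geq2$, we characterise the closed invariant submanifolds of a diffeomorphism which persist under $C^r$-perturbations, with no assumption of uniqueness or local maximality. This answers a question of Berger and Bounemoura for these values of $r$. The criterion involves neither hyperbolicity nor domination. The persistent submanifolds are the limits of invariant submanifolds whose normal bundle satisfies a transversality condition, up to a finite-dimensional fixed point problem which only arises at resonant sinks and sources. We also show that every closed invariant $C^r$-submanifold of a $C^r$-generic diffeomorphism satisfies this condition and persists. Finally, for $r\geq1$, transversality implies the persistence of smooth invariant foliations, in particular of bundles over Axiom A diffeomorphisms with strong transversality which are normally hyperbolic over the non-wandering set, as conjectured by Berger.
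\end{abstract}

\section{Introduction}

\paraga Let $f$ be a $C^r$-diffeomorphism of a manifold $M$, and $N$ a closed $C^r$-submanifold with $f(N)=N$. One says that $N$ is \emph{$C^r$-persistent} if every diffeomorphism $C^r$-close to $f$ has an invariant submanifold $C^r$-close to $N$. Berger and Bounemoura asked for the conditions under which this happens (\cite{BB13}, Question~1).

The question does not require the perturbed submanifold to be unique, and this takes it outside the classical theory. A persistent submanifold may belong to an infinite-dimensional family of invariant submanifolds, and it need not carry any dominated splitting.

\paraga The classical sufficient condition is $r$-normal hyperbolicity (\cite{Fen71}, \cite{HPS77}). For $r=1$, Ma\~n\'e showed that it is also necessary if the perturbed submanifold is required to be the maximal invariant set of a fixed neighbourhood (\cite{Man78}). Without this requirement, weaker sufficient conditions are known. Osipenko studied the $C^1$-persistence of locally non-unique invariant manifolds of differential equations (\cite{Osi85}, \cite{Osi96}), and the idea that a transversality condition can replace normal hyperbolicity is his. Berger and Bounemoura kept the domination, but replaced hyperbolicity by a topological condition. Near an attracting fixed point, de la Llave constructed invariant manifolds under non-resonance conditions instead of domination (\cite{Lla97}). Topological methods need no condition on the rates, but they produce invariant sets rather than submanifolds (\cite{Flo90}, \cite{CK18}, \cite{SC26}).

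Structural stability suggests what an answer should look like. Anosov diffeomorphisms are stable, with a unique conjugacy. When uniqueness is given up, the right condition is Axiom A with strong transversality. It is sufficient by Robbin and Robinson (\cite{Rob71}, \cite{Rob76}), and necessary in the $C^1$-topology by Ma\~n\'e (\cite{Man88}). It says that every tangent vector is the sum of a vector contracted in the future and a vector contracted in the past (\cite{Man77}). Berger conjectured that the Robbin--Robinson theorem and the theorem of Hirsch, Pugh and Shub are two cases of a single statement on laminations (\cite{Ber07}, Conjecture~3, and \cite{Ber09}, Conjecture~0.11). He proved it for $r=1$ and bundles over a surface.

\paraga In this paper we answer the question of Berger and Bounemoura for every integer $r\geq2$. We call $f$ \emph{$r$-normally transverse} at $N$ if every normal vector is the sum of two vectors which are dominated at order $r$ by the tangent dynamics, one in the future and the other in the past. Our main result, Theorem~\ref{main}, is a necessary and sufficient condition for persistence, with no hypothesis on $f$ or $N$. When the periodic orbits of $f$ have no resonance, it reads as follows: \emph{$N$ is $C^r$-persistent if and only if it is a $C^r$-limit of invariant submanifolds at which $f$ is $r$-normally transverse.} The same methods give a Kupka--Smale theorem for invariant submanifolds (Theorem~\ref{generic}), and a persistence theorem for smooth foliations (Theorem~\ref{fol}) which proves Berger's conjecture for smooth bundles over a base of any dimension.

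As in \cite{BB13}, invariant submanifolds will be obtained from Schauder's theorem, and their smoothness will be proved afterwards. For the converse, the difficulty is that a single perturbation has to destroy all the invariant submanifolds near $N$ which are not normally transverse, while their position is unknown. We do this by superposing rapidly oscillating perturbations, and no closing lemma is used. The submanifold which survives has only a bounded derivative of order $r$, and we make it $C^r$ by averaging along the dynamics.

Normal transversality is defined in section~\ref{s2}, the characterisation is stated in section~\ref{s3}, and foliations are discussed in section~\ref{s4}. Section~\ref{s5} contains the proofs.

\section{Normally transverse submanifolds}\label{s2}

\paraga Throughout, $r\geq1$ is an integer, $M$ is a smooth closed Riemannian manifold and $f\in\Diff^r(M)$. Submanifolds are compact, connected, without boundary, and of dimension $n$ with $0<n<\dim M$. Two of them are $C^r$-close if they are the images of $C^r$-close embeddings.

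\begin{definition}
An $f$-invariant $C^r$-submanifold $N$ is $C^r$-persistent if, for every $C^r$-neighbourhood $\mathcal N$ of $N$, every $g$ in some neighbourhood of $f$ in $\Diff^r(M)$ has an invariant submanifold in $\mathcal N$.
\end{definition}

Let $\nu=TM_{|N}/TN$ be the normal bundle. For $k\in\Z$, we write $F^k_x$ and $A^k_x$ for the maps induced by $T_xf^k$ on $T_xN$ and on $\nu_x$. We denote by $m(F)=\|F^{-1}\|^{-1}$ the conorm of an isomorphism $F$, and we set
\[ S_x=\Big\{v\in\nu_x \;\Big|\; \lim_{k\to+\infty}\frac{|A^k_xv|}{m(F^k_x)^r}=0\Big\},\quad
U_x=\Big\{v\in\nu_x \;\Big|\; \lim_{k\to-\infty}\frac{|A^k_xv|}{m(F^k_x)^r}=0\Big\}. \]

\begin{definition}
The diffeomorphism $f$ is $r$-normally transverse at $N$ if $\nu_x=S_x+U_x$ for every $x\in N$.
\end{definition}

We also say that $N$ is $r$-normally transverse; this makes sense as soon as $N$ is $C^1$. The sum need not be direct, and the dimensions may vary with $x$. The condition follows from $r$-normal hyperbolicity and, for $r=1$, from the cone condition of \cite{BB13}.

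\paraga Normal transversality is not quite enough for persistence, but the remaining obstruction is carried by finitely many points. By a \emph{sink} or a \emph{source} we mean a hyperbolic attracting or repelling periodic point of $f_{|N}$. Such a point $p$, of period $q$, is \emph{exceptional} if
\[ |\mu|=|\lambda|^t \]
for some eigenvalue $\mu$ of $A^q_p$, some eigenvalue $\lambda$ of $F^q_p$ and some $t\in[0,r]$. We will see that a normally transverse submanifold has finitely many exceptional points.

The $(r-1)$-jets of $n$-dimensional submanifolds of $M$ form a finite-dimensional manifold, which is $M$ itself if $r=1$. Any $g\in\Diff^r(M)$ induces a $C^1$-diffeomorphism $\hat g$ of this manifold. The \emph{marking} of a normally transverse submanifold is the set of its $(r-1)$-jets at its exceptional points. It is a finite, possibly empty, union of periodic orbits of $\hat f$.

\begin{definition}
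A marking $\fm$ is continued along a sequence $g_j\to f$ in $\Diff^r(M)$ if, for $j$ large, there are $\hat g_j$-invariant sets $\fm_j$ with the cardinality of $\fm$ which converge to $\fm$. A family of markings is essential if every sequence $g_j\to f$ has a subsequence along which some member of the family is continued.
\end{definition}

For a single marking, this is an adaptation of Fort's notion of essential fixed point (\cite{For50}). The empty marking is essential. Since $\hat f$ commutes with the projections onto jets of lower order, the eigenvalues of $T\hat f^q$ at the jet of $N$ at $p$ are those of $F^q_p$ together with the numbers
\[ \mu/(\lambda_1\cdots\lambda_k),\quad 0\leq k\leq r-1, \]
where $\mu$ is an eigenvalue of $A^q_p$ and the $\lambda_i$ are eigenvalues of $F^q_p$. If none of them equals $1$, at any exceptional point, we call the marking \emph{non-resonant}. It is then essential, by the implicit function theorem. More generally, so is a marking made of isolated periodic points of non-zero index.

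\begin{theorem}\label{suff}
Let $r\geq1$, and let $f\in\Diff^r(M)$ be $r$-normally transverse at an invariant $C^r$-submanifold $N$. Then $N$ is $C^r$-persistent if and only if its marking is essential.
\end{theorem}

For $r=1$ this is close to the work of Osipenko, and we claim no priority in that case.

\paraga The various cases can be seen on a variant of an example of \cite{BB13}. Let $\T=\R/2\pi\Z$, and near $N=\T\times\{0\}$ let
\[ f(\theta,y)=\big(\theta-\tfrac12\sin\theta,\ c(\theta)y+y^3\big), \]
where $c$ is smooth and positive, with $c(\pi)>(3/2)^r$. Then $U_\theta=\nu_\theta$ for $\theta\neq0$, so $N$ is $r$-normally transverse exactly when $c(0)\neq2^{-r}$.

If $c(0)<2^{-r}$, the marking is empty and $N$ persists. Yet the normal direction is strongly contracted at $0$ and strongly expanded at $\pi$, so there is no dominated splitting having $TN$ as one of its bundles. If $2^{-r}<c(0)\leq1$, the sink $0$ is exceptional, and the marking is non-resonant unless $c(0)$ is a power of $2$. If $c(0)=1$, it is resonant but essential: the fixed point is continued because its index is not zero, and the jet above it is continued by the implicit function theorem. If in this last case $y^3$ is replaced by $y^2$, a small vertical translation removes the fixed point, and the invariant circle with it.

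\section{Persistent submanifolds}\label{s3}

\paraga A $C^r$-limit of persistent submanifolds of $f$ is persistent, by definition. So no open condition can characterise persistence. For instance, for
\[ f(\theta,y)=\big(\theta+\alpha,\ y+e^{-1/y^2}\sin(1/y)\big), \]
the circle $y=0$ has $S=U=\{0\}$, but it persists since the circles $y=1/k\pi$ are normally hyperbolic. Our main theorem says that passing to the limit is the only phenomenon to be added to those of section~\ref{s2}.

\begin{theorem}\label{main}
Let $r\geq2$, $f\in\Diff^r(M)$, and let $N$ be an invariant $C^r$-submanifold. Then $N$ is $C^r$-persistent if and only if every $C^r$-neighbourhood of $N$ contains $r$-normally transverse invariant submanifolds of $f$, and their markings form an essential family.
\end{theorem}

We stress that these submanifolds are invariant by $f$ itself, and not by perturbations of $f$. Let us call $f$ \emph{non-resonant} if, at each periodic point, the eigenvalues are simple and none is a product of $k$ of the others with $0\leq k\leq r-1$, repetitions being allowed. All markings are then non-resonant, which gives the following.

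\begin{corollary}
Let $r\geq2$ and let $f\in\Diff^r(M)$ be non-resonant. The set of $C^r$-persistent submanifolds of $f$ is the $C^r$-closure of the set of its $r$-normally transverse invariant submanifolds.
\end{corollary}

\paraga By the Kupka--Smale theorem, all periodic points of a generic diffeomorphism are hyperbolic. Here is the corresponding statement in positive dimension. It shows that limits and resonances are both non-generic.

\begin{theorem}\label{generic}
Let $r\geq2$. For $f$ in a residual subset of $\Diff^r(M)$, every invariant $C^r$-submanifold is $r$-normally transverse and $C^r$-persistent. Those on which $f$ is chain recurrent are $r$-normally hyperbolic, and there are at most countably many of them.
\end{theorem}

\paraga Let us say what is not proved here. At resonant periodic orbits, Theorem~\ref{main} reduces the problem to the persistence of periodic points in finite dimension, and we do not study that problem further. Also, we have no converse to Theorem~\ref{suff} for $r=1$. Our argument uses that the graph transform is affine in the derivative of highest order, which is true only for $r\geq2$.

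\begin{question}
Does Theorem~\ref{main} hold for $r=1$? What replaces it for $r=\infty$?
\end{question}

\section{Normally transverse foliations}\label{s4}

\paraga Let $\mathcal F$ be a smooth foliation of $M$ whose leaves, not necessarily compact, are permuted by $f$. We define $F$ and $A$ as before, on $T\mathcal F$ and on $\nu=TM/T\mathcal F$. We say that $\mathcal F$ is \emph{$C^r$-persistent} if, for every $g$ which is $C^r$-close to $f$, there is a homeomorphism $H$ of $M$ with the following properties. The point $H^{-1}gH(x)$ lies in a small plaque through $f(x)$, for every $x$. The derivatives of $H$ along the leaves exist up to order $r$ and are continuous on $M$. Finally $H$ tends to the identity, uniformly with these derivatives, as $g$ tends to $f$.

\begin{theorem}\label{fol}
Let $r\geq1$. Assume that for every $x\in M$, every $v\in\nu_x$ can be written $v=v^++v^-$, where
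\[ \frac{|A^k_xv^\pm|}{\min\{1,m(F^k_x)^r\}}\longrightarrow0\quad\text{exponentially fast as }k\to\pm\infty. \]
Then $\mathcal F$ is $C^r$-persistent.
\end{theorem}

For normally hyperbolic smooth foliations this is proved in \cite{HPS77}. For the foliation by points, with the denominator replaced by $1$, it is the theorem of Robbin and Robinson.

\paraga The following consequence was obtained in \cite{Ber07} and \cite{Ber09} when $r=1$ and the base is a surface. Berger's conjecture also covers laminations which are only continuous in the transverse direction, and we do not treat those.

\begin{corollary}
Let $M\to B$ be a smooth fibre bundle, and let $f\in\Diff^r(M)$, $r\geq1$, cover a diffeomorphism $b$ which satisfies Axiom A and strong transversality. If $f$ is $r$-normally hyperbolic to the fibres over the non-wandering set of $b$, then the foliation by fibres is $C^r$-persistent.
\end{corollary}

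Indeed, $\nu$ is the pull-back of $TB$ and $A=Tb$. By strong transversality, $v=v^++v^-$ with $v^+$ tangent to a stable manifold of $b$ and $v^-$ tangent to an unstable one. As $k\to+\infty$, the direction of $A^k_xv^+$ approaches the stable bundle over the non-wandering set. Near this bundle, some iterate $A^L$ multiplies norms by less than $\frac12\min\{1,m(F^L)^r\}$. As the conorm is supermultiplicative, $v^+$ satisfies the hypothesis of Theorem~\ref{fol}, and so does $v^-$ by symmetry.

\section{Proofs of the theorems}\label{s5}

We will use three classical results. By the Schauder--Tychonoff theorem, a continuous map of a non-empty compact convex subset of a locally convex space into itself has a fixed point. By the Kupka--Smale theorem, the periodic points of a generic element of $\Diff^r(M)$ are hyperbolic, hence countable. By a theorem of Selgrade (\cite{Sel75}, see also \cite{SS76}), a vector bundle automorphism over a chain recurrent homeomorphism of a compact metric space is hyperbolic if it has no non-zero bounded orbit.

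\paraga We begin with notation for graphs. Let $N$ be a smooth submanifold, not necessarily invariant. We identify a tubular neighbourhood of $N$ with a smooth Euclidean vector bundle $\pi:V\to N$, endowed with a connection. For a section $u$, we denote by $D^ku$ the symmetrised covariant derivative of order $k$. In coordinates, it differs from the usual derivative by terms of lower order. Tensors carry their Euclidean norm, $\|D^ku\|$ is the essential supremum of this norm, and $\|u\|_r=\max_{k\leq r}\|D^ku\|$.

Let $X$ be the space of sections whose derivative of order $r-1$ is Lipschitz, with the norm $\|\cdot\|_r$. Its closed balls are compact for the $C^0$-topology, which coincides on them with the $C^{r-1}$-topology. We apply to a section the words defined for its graph.

Given a diffeomorphism $g$ and a section $u$, put $h=\pi\circ g\circ u$. When $h$ is invertible, $g$ maps the graph of $u$ to that of $\Gamma_gu=g\circ u\circ h^{-1}$. The tangent and normal actions of $Tg$ are identified with $F_x=T_xh$ and with maps $A_x:V_x\to V_{h(x)}$. In coordinates $(x,y)$ we have $g=(g_1,g_2)$, and $u'=\Gamma_gu$ satisfies
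\[ u'(g_1(x,u(x)))=g_2(x,u(x)). \]
Let us differentiate $r\geq2$ times. Then $\partial^ru'$ appears composed with $F$ in each argument, and $\partial^ru$ appears multiplied by $\partial_yg_2-\partial u'\,\partial_yg_1=A$. Hence, almost everywhere,
\begin{equation}\label{chain}
D^r(\Gamma_gu)(h(x))=\Theta_x\big(D^ru(x)\big),
\end{equation}
where $\Theta_x$ is an \emph{affine} map depending continuously on $g\in\Diff^r(M)$ and on the $(r-1)$-jet of $u$ at $x$. Its linear part is $Q\mapsto A_xQF_x^{-1}$, where $F_x^{-1}$ acts on each argument. For $r=1$, formula~(\ref{chain}) holds with a fractional linear map $\Theta_x$, whose differential at $Du(x)$ is given by the same expression.

\paraga Next we study normal transversality as a property of a pair $(h,A)$, where $h$ is a $C^1$-diffeomorphism of $N$, $F=Th$, and $A$ is a continuous automorphism of $V$ over $h$. For $x\in N$ and non-zero covectors $\xi\in T_x^*N$ and $\eta\in V_x^*$, we write
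\[ x_k=h^k(x),\quad \xi_k=\xi\circ(F^k_x)^{-1},\quad \eta_k=\eta\circ(A^k_x)^{-1},\quad a_k=\frac{|\eta_k|}{|\xi_k|^r}. \]
The first lemma is a weighted form of the known duality between transversality and the absence of bounded orbits (\cite{Man77}, \cite{SS76}).

\begin{lemma}\label{dual}
The following are equivalent.
\begin{itemize}
\item[(i)] $V_x=S_x+U_x$ for all $x$.
\item[(ii)] For all $x,\xi,\eta$, the sequence $(a_k)_{k\in\Z}$ is unbounded.
\item[(iii)] There is $L\geq1$ such that each $V_x$ has endomorphisms $\Pi^\pm$ with $\Pi^++\Pi^-=\Id$ and $\|A^{\pm L}_x\Pi^\pm\|<\frac18m(F^{\pm L}_x)^r$.
\end{itemize}
In particular, the condition is open in $(h,A)$ for the $C^1\times C^0$-topology. When it holds, there is a constant $C$ such that every $v\in V_x$ is a sum $v^++v^-$ with
\begin{equation}\label{block}
|A_x^{\pm jL}v^\pm|\leq C2^{-j}|v|\prod_{0\leq i<j}m\big(F^{\pm L}_{x_{\pm iL}}\big)^r,\quad j\geq0.
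\end{equation}
\end{lemma}

\begin{proof}
Assume (i). Then $\eta(v)\neq0$ for some $v\in S_x\cup U_x$. We have $|\eta(v)|\leq|\eta_k||A^k_xv|$ and $|\xi_k|\leq|\xi|/m(F^k_x)$, and (ii) follows.

Assume (ii). By compactness, there is $L_0$ such that $\max_{|k|\leq L_0}a_k\geq2a_0$ for all $x,\xi,\eta$. Starting from $k=0$, we can therefore make jumps of length at most $L_0$, each of which at least doubles $a_k$. We leave the interval $(-L,L)$ after at least $L/L_0$ jumps, and land within $L_0$ of $\pm L$. Hence $a_0\leq C2^{-L/L_0}\max\{a_L,a_{-L}\}$.

Choose a unit covector $\xi$ such that $|\xi_{\pm L}|\geq\frac12m(F_x^{\pm L})^{-1}$ for both signs; a bisector of the two most expanded directions will do. Let $G_\pm=m(F_x^{\pm L})^r(A_x^{\pm L})^{-1}$. For $L$ large we obtain $|\eta|\leq\frac19\max_\pm|\eta\circ G_\pm|$ for all $\eta$. So the map $(G_+,G_-):V_{x_L}\oplus V_{x_{-L}}\to V_x$ has a right inverse $(H_+,H_-)$ of norm at most $\frac19$, and $\Pi^\pm=G_\pm H_\pm$ gives (iii).

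Assume (iii). Consider the sequences $z_j\in V_{x_{jL}}$, $j\in\Z$, with the norm $\sup2^{|j|}|z_j|$. Define an operator $B$ on them by $(Bz)_{j+1}=\beta_j^{-r}A^Lz_j$, where $\beta_j=m(F^L_{x_{jL}})$ for $j\geq0$ and $\beta_j=\|F^L_{x_{jL}}\|$ for $j<0$. Then $B\Pi^++B^{-1}\Pi^-$ has norm at most $\frac12$, and
\[ (\Id-B)(\Pi^+-B^{-1}\Pi^-)=\Id-(B\Pi^++B^{-1}\Pi^-). \]
So $\Id-B$ has a right inverse, bounded uniformly in $x$. Let $z$ be the image by this right inverse of the sequence equal to $v$ at $j=0$ and to zero elsewhere. Then $v^+=z_0$ and $v^-=-(Bz)_0$ satisfy~(\ref{block}). This implies (i), since the conorm is supermultiplicative.
\end{proof}

The next lemma is essentially due to Pliss (\cite{Pli72}).

\begin{lemma}\label{pliss}
Let $c>0$. There are only finitely many points $x$ such that $\prod_{i<j}m(F_{x_i})\geq e^{cj}$ for infinitely many $j>0$, and they are sources.
\end{lemma}

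\begin{proof}
The sequence $e^{-cj/2}\prod_{i<j}m(F_{x_i})$ is unbounded, so it has infinitely many record times. If $j$ is a record time and $l\leq j$, then $\prod_{j-l\leq i<j}m(F_{x_i})\geq e^{cl/2}$. By induction on $l$, the map $h^{-l}$ is then $e^{-cl/4}$-Lipschitz on the ball $B(x_j,2\rho)$, where $\rho>0$ depends only on $h$ and $c$.

Let $y$ be an accumulation point of these $x_j$. Take record times $j<j'$ with $j'-j$ large and $x_j,x_{j'}$ close to $y$. Then $h^{j-j'}$ is a contraction of the closed ball $B(y,\rho)$ into itself, so this ball lies in the basin of a source. As $x$ has arbitrarily large iterates in the ball, $x$ lies on the orbit of this source. Finally, distinct orbits of sources have disjoint basins, and only finitely many of these can contain a ball of radius $\rho$.
\end{proof}

We can now show that domination at order $r$ forces a true contraction, except at the exceptional points. Let $c_k=1/(16k^2)$ for $k\neq0$, so that $\sum c_k<\frac14$.

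\begin{lemma}\label{partition}
Let $(h,A)$ be $r$-normally transverse. Then the set $P$ of exceptional points is finite. There are $s\in(r-1,r)$ and finitely many smooth endomorphisms $\Pi_k$ of $V$, $k\neq0$, with $\sum\Pi_k=\Id$, such that for all $x$,
\begin{equation}\label{part}
\|A^k_x\Pi_k\|\leq c_k\,m(F^k_x)^r,\qquad \|A^k_x\Pi_k\|\,\omega(x)\leq c_k\,\omega(x_k),
\end{equation}
where $\omega=d(\cdot,P)^s$, and $\omega=1$ if $P$ is empty.

These inequalities remain true, with the same $s$ and $\Pi_k$, for any $(h',A',P')$ such that $h'$ is Lipschitz-close to $h$, $A'$ is $C^0$-close to $A$, and $P'$ is an $h'$-invariant set close to $P$ with the same cardinality. If $h'$ is $C^1$, then $(h',A')$ has no exceptional point outside $P'$.
\end{lemma}

\begin{proof}
At a point $p$ of period $q$, let $\lambda_-\leq\lambda_+$ be the extreme moduli of the eigenvalues of $F^q_p$. Then $S_p$ and $U_p$ are the sums of the generalised eigenspaces of $A^q_p$ with $|\mu|<\lambda_-^r$ and $|\mu|>\lambda_+^r$ respectively. They span $V_p$, so a source is exceptional if and only if $A^q_p$ has an eigenvalue of modulus at least $1$ on $S_p$.

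Apply Lemma~\ref{pliss} to $h^L$, with $e^{cr}=\sqrt2$. It shows that the vectors $v^+$ of~(\ref{block}) are exponentially contracted in the future, unless $x$ is one of finitely many sources. At a source $p$ they span $S_p$, so they are all contracted exactly when $p$ is not exceptional. Thus the exceptional sources are finite in number, and $v^+$ is exponentially contracted at every other point. The same holds for sinks and $v^-$ after reversing time.

Fix $x$. Decomposing a basis of $V_x$, we get endomorphisms $\Pi_x^\pm$ with sum $\Id$ whose images are spanned by vectors $v^\pm$. We claim that for $k$ large, $\Pi^+_x$ satisfies~(\ref{part}) in a neighbourhood of $x$, and does so for all nearby $(h',A',P')$. For the first inequality this follows from~(\ref{block}). For the second there are three cases.

If the forward orbit of $x$ stays away from $P$, it follows from the exponential contraction of $v^+$.

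If $x\in P$, then~(\ref{block}) gives $\|A^k_x\Pi_x^+\|<c_km(F^k_x)^s$ for $k$ large, provided $s$ is close enough to $r$. As $P$ is finite, we can fix such an $s$. The claim follows because $d(h'^k(y),P')\geq(m(F^k_x)-o(1))\,d(y,P')$ when $y\to x$ and $(h',P')\to(h,P)$.

In the remaining case, $x\notin P$ is attracted by a sink of $P$, since a forward orbit cannot accumulate on a source without containing it. Let $\lambda=\lambda_-^{1/q}<1$ for this sink. Then $d(x_k,P)\geq\lambda^ke^{-o(k)}$, while the product in~(\ref{block}) is at most $\lambda^{rjL}e^{o(j)}$. Hence $\|A^k_x\Pi^+_x\|\leq2^{-k/L}e^{o(k)}\omega(x_k)$, which proves the claim.

The same holds for $\Pi_x^-$ and $-k$. So each $x$ has a neighbourhood and an integer $k(x)$ which work for smooth extensions of $\Pi_x^\pm$ with sum $\Id$. Take a finite subcover and a subordinate partition of unity $(\chi_x)$, and set $\Pi_{\pm k}=\sum_{k(x)=k}\chi_x\Pi_x^\pm$. This gives~(\ref{part}).

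Finally, let $x\notin P'$ be exceptional for $(h',A')$, with $|\mu|=|\lambda|^t$. Take complex eigencovectors $\xi$ and $\eta$ for $\lambda$ and $\mu$. The positive sequence $b_k=|\eta_k|\,|\xi_k|^{-t}\omega(x_k)^{1-t/r}$ is periodic. We have $\eta=\sum\eta_k\circ A'^k_x\Pi_k$. Taking the geometric mean of the two inequalities~(\ref{part}), with weights $t/r$ and $1-t/r$, we get $b_0\leq\sum c_kb_k$. This is absurd if $x$ is chosen on its orbit so that $b_0$ is maximal.
\end{proof}

\paraga The following proposition constructs invariant sections. It will be used to prove persistence, with $u_0=0$. It will also be used with $g_j=f$, to replace an invariant section in $X$ by one of class $C^r$ with almost the same norm.

\begin{proposition}\label{exist}
Let $u_0\in X$ be $f$-invariant and $r$-normally transverse, with $u_0=0$ if $r=1$, and let $\eps=\|D^ru_0\|$. Assume that its marking is continued by $\fm_j$ along a sequence $g_j\to f$. Then, given $\sigma>0$, for $j$ large $g_j$ has an invariant section $u_j$ of class $C^r$ such that the elements of $\fm_j$ are jets of $u_j$,
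\[ \|D^ru_j\|\leq\eps+\sigma\quad\text{and}\quad\|u_j-u_0\|_{r-1}\to0. \]
\end{proposition}

\begin{proof}
We write $g=g_j$ and mostly omit the index $j$. The symbol $o(1)$ refers to $j\to\infty$, and all estimates are for $j$ large. Let $(h_0,A)$ be the pair attached to $f$ and $u_0$, and let $P$, $s$ and $\Pi_k$ be given by Lemma~\ref{partition}. We assume $\sigma\leq1$ and put $\tau=\eps+\sigma$.

We will choose an integer $\ell$, and then a small number $\gamma>0$. The constants implied by $O(\cdot)$ may depend on $\ell$, but not otherwise on $\sigma$, $\gamma$ or $j$. When $\eps=0$, in particular when $r=1$, we take $\ell=1$. The choice of $\gamma$ is then independent of $\sigma$, and in that case we assume $\sigma\leq\gamma$.

\step{Step 1: the equation.}

Let $P_j\subset N$ be the set of base points of $\fm_j$. Put $\omega=d(\cdot,P_j)^s$, or $\omega=1$ if $P_j$ is empty, and $|y|_\omega=\sup|y|/\omega$ for a section $y$.

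Mollify $u_0$ at scale $1/j$, using charts and a fixed partition of unity. Then add a smooth section, tending to zero in the $C^r$-topology, so that the result $\hat u$ has the jets $\fm_j$. The section $\hat u$ is smooth and tends to $u_0$ in $C^{r-1}$ and in $C^1$. Moreover, in a chart, $D^r\hat u(x)$ is within $o(1)$ of an average of $D^ru_0$ over points at distance $o(1)$ from $x$.

The error $e=\Gamma_g\hat u-\hat u$ is bounded in $X$, and its $(r-1)$-jet vanishes on $P_j$. So $|e|=O(d(\cdot,P_j)^r)$. As $\|e\|=o(1)$ and $s<r$, we get $|e|_\omega=o(1)$.

Call a section depending on $j$ \emph{small} if it is bounded in $X$ and is $o(1)$ in $C^0$, hence in $C^{r-1}$. We look for $u=\hat u+w$, where $w$ is small, $|w|_\omega<\infty$ and $\|D^ru\|\leq\tau$. The map $h=\pi\circ g\circ u$ then permutes $P_j$. It tends to $h_0$ in $C^1$ if $r\geq2$, and it is at Lipschitz distance $O(\gamma)$ from $h_0$ if $r=1$. The derivatives of $h^{\pm1}$ up to order $r$ are bounded.

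Choose isomorphisms $\tilde A(x,x'):V_x\to V_{x'}$, depending smoothly on $(x,x')$ near the graph of $h_0$, with $\|\tilde A(x,h_0(x))-A_x\|\leq\gamma$. Define a linear operator $\cA$ and a section $R$, both depending on $w$, by
\[ (\cA y)(h(x))=\tilde A(x,h(x))\,y(x),\qquad R=\Gamma_gu-\hat u-\cA w. \]
Then $u$ is invariant if and only if $(\Id-\cA)w=R$.

Let $J_k=\sum_{0\leq i<k}\cA^i$ for $k\geq0$ and $J_k=-\sum_{k\leq i<0}\cA^i$ for $k<0$, so that $(\Id-\cA)J_k=\Id-\cA^k$. We put
\[ J=\sum_kJ_k\Pi_k,\quad E=\sum_k\cA^k\Pi_k,\quad \mathcal C=\frac1\ell\sum_{k=0}^{\ell-1}J_k,\quad \mathcal M=\frac1\ell\sum_{k=0}^{\ell-1}\cA^k. \]
The operator $J$ is a truncated form of Robbin's right inverse (\cite{Rob71}). We have $(\Id-\cA)J=\Id-E$ and $(\Id-\cA)\mathcal C=\Id-\mathcal M$. Therefore any fixed point of the map
\[ \Psi(w,z)=(Jz+\mathcal CR,\ Ez+\mathcal MR) \]
satisfies $(\Id-\cA)w=R$.

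\step{Step 2: estimates.}

If $y$ is small, so are $\cA^{\pm1}y$ and $\Pi_ky$, and
\begin{equation}\label{top}
D^r(\cA y)(h(x))=\tilde A(x,h(x))\,D^ry(x)\,(T_xh)^{-1}+o(1),
\end{equation}
since every other term contains a derivative of $y$ of order less than $r$. Similar formulas hold for $\cA^{-1}$ and $\Pi_k$. For $\gamma$ small, (\ref{part}) applies to $(h,\tilde A,P_j)$. So, for $z$ small,
\begin{equation}\label{EJ}
\begin{aligned}
|Ez|_\omega&\leq\tfrac14|z|_\omega, & \|D^rEz\|&\leq\tfrac14\|D^rz\|+o(1),\\
|Jz|_\omega&\leq C|z|_\omega, & \|D^rJz\|&\leq C\|D^rz\|+o(1),
\end{aligned}
\end{equation}
where $C\geq1$ depends only on $f$, $u_0$ and the $\Pi_k$. Here we used that $\omega\circ h/\omega$ is bounded above and below. We now fix $\ell$ such that $2\eps/\ell\leq\sigma/(4C)$.

Let us estimate $R$, which is small. Translate the fibres so that $\hat u$ becomes the zero section. In a local trivialisation, the fibre component of $g$ then has vertical derivative $A_x+o(1)$ on the segment from $0$ to $w(x)$. Its values at the endpoints are $e(\pi g\hat u(x))$ and $(\Gamma_gu-\hat u)(h(x))$. By the mean value inequality,
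\begin{equation}\label{Rweak}
|R|_\omega\leq O(|e|_\omega)+O(\gamma)|w|_\omega.
\end{equation}
The same bound follows for $\mathcal CR$ and $\mathcal MR$. We claim that
\begin{equation}\label{Rtop}
\|D^r(\hat u+\mathcal CR)\|\leq\eps+O(\gamma\tau),\qquad \|D^r\mathcal MR\|\leq2\eps/\ell+O(\gamma\tau).
\end{equation}

Suppose $r\geq2$. Let $\Theta_x$ be the affine maps~(\ref{chain}) attached to $g$ and $u$. They act on tensor fields by $(\Theta Q)(h(x))=\Theta_x(Q(x))$. Put $Q=D^r\hat u$. Since $\|D^rw\|=O(\tau)$, formulas~(\ref{chain}) and~(\ref{top}) give $D^rR=\Theta Q-Q+O(\gamma\tau)$, and then
\[ D^r(\cA^kR)=\Theta^{k+1}Q-\Theta^kQ+O(\gamma\tau),\quad0\leq k<\ell. \]
The sums telescope:
\[ D^r(\hat u+\mathcal CR)=\frac1\ell\sum_{k=0}^{\ell-1}\Theta^kQ+O(\gamma\tau),\qquad D^r\mathcal MR=\frac{\Theta^\ell Q-Q}{\ell}+O(\gamma\tau). \]
Up to $o(1)$, $Q(x)$ is an average of values $D^ru_0(x')$ with $d(x,x')=o(1)$. The affine map $\Theta_{h^{k-1}(x)}\circ\cdots\circ\Theta_x$ is within $o(1)$ of the corresponding map for $f$ and $u_0$ at $x'$. Since $u_0$ is invariant, the latter sends $D^ru_0(x')$ to $D^ru_0(h_0^k(x'))$, whose norm is at most $\eps$. Affine maps commute with averages, so $\|\Theta^kQ\|\leq\eps+o(1)$ for $k\leq\ell$. This proves~(\ref{Rtop}).

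Suppose $r=1$. Then $\mathcal C=0$, $\mathcal M=\Id$ and $\|D\hat u\|=o(1)$. Regard $D(\Gamma_gu)(h(x))$ and $D(\cA w)(h(x))$ as functions of $Dw(x)$. Both are $o(1)$ at the origin. On the ball of radius $2\sigma\leq2\gamma$, both have differential $Q\mapsto A_xQ(T_xh_0)^{-1}$ up to $O(\gamma)$. So $\|DR\|=O(\gamma\sigma)$, and~(\ref{Rtop}) holds again.

\step{Step 3: existence.}

Let $t=|e|_\omega^{1/2}+1/j$, and let $\mathcal W$ be the set of $(w,z)\in X\times X$ such that
\[ |w|_\omega\leq2Ct,\quad|z|_\omega\leq t,\quad\|D^r(\hat u+w)\|\leq\eps+\sigma,\quad\|D^rz\|\leq\frac{\sigma}{2C}. \]
This set contains $(0,0)$, it is convex and $C^0$-compact, and $\Psi$ is $C^0$-continuous on it. The estimates of Step~2 are uniform on $\mathcal W$. By~(\ref{EJ}), (\ref{Rweak}) and~(\ref{Rtop}), the image $(w',z')$ of an element of $\mathcal W$ satisfies
\[ |w'|_\omega\leq(C+O(\gamma))t,\qquad|z'|_\omega\leq(\tfrac14+O(\gamma))t, \]
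\[ \|D^r(\hat u+w')\|\leq\eps+\frac\sigma2+O(\gamma\tau),\qquad\|D^rz'\|\leq\frac{3\sigma}{8C}+O(\gamma\tau). \]
So $\Psi(\mathcal W)\subseteq\mathcal W$ if $\gamma$ is small, and $\Psi$ has a fixed point $(w,z)$. The section $u_j=\hat u+w$ is invariant. As $s>r-1$, the $(r-1)$-jet of $w$ vanishes on $P_j$, so $u_j$ has the jets $\fm_j$.

\step{Step 4: smoothness.}

Fix $j$ large, and the fixed point $(w,z)$. For $y\in X$, let $[y]$ be the distance from $D^ry$ to the space of continuous tensor fields. Recall that $\hat u$ is smooth, and that all derivatives of order less than $r$ are continuous.

By the computations of Step~2, $D^rR(h(x))$ is a continuous function of $x$ and $D^rw(x)$, which is $O(\gamma)$-Lipschitz in the second variable. Replacing $D^rw$ by a continuous approximation with the same bound, we get $[R]\leq O(\gamma)[w]$.

Likewise, the left-hand side of~(\ref{top}) is a continuous function of $x$, $D^ry(x)$ and $D^rw(x)$. It depends on $D^ry(x)$ only through the displayed term. It depends on $D^rw(x)$ only through the derivative of order $r$ of $h$, which is multiplied by $y$ or $Dy$. For the sections we consider, these are $O(\gamma)$, so this dependence is $O(\gamma)$-Lipschitz. The same holds for $\cA^{-1}$. Using~(\ref{part}) as in~(\ref{EJ}), the equation $\Psi(w,z)=(w,z)$ gives
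\begin{equation}\label{semi}
[w]\leq C[z]+O(\gamma)[w],\qquad[z]\leq\tfrac14[z]+O(\gamma)[w].
\end{equation}
For $\gamma$ small this forces $[w]=[z]=0$. So $u_j$ is of class $C^r$.
\end{proof}

\paraga We turn to the destruction of invariant sections. Here $r\geq2$, and $0<\eps\leq1$ is fixed. Let $\cK(g)$ be the set of $g$-invariant sections $u\in X$ with $\|u\|_r\leq\eps$, endowed with the $C^{r-1}$-topology. If $g_j\to g$ in the $C^1$-topology and $u_j\in\cK(g_j)$, then a subsequence converges to some $u\in\cK(g)$, and the pairs $(h,A)$ converge as well. In particular $\cK(g)$ is compact.

We say that $u\in\cK(g)$ is \emph{$K$-transverse} if, for all $x,\xi,\eta$ and all $L\geq1$,
\begin{equation}\label{star}
\sum_{k=1}^La_k^2\leq K(a_0^2+a_L^2).
\end{equation}
This condition passes to limits. It implies $r$-normal transversality, by Lemma~\ref{dual}. Indeed, if $(a_k)$ were bounded, then~(\ref{star}) applied along the orbit would show that $\sum_{k\in\Z}a_k^2$ is finite. Then $a_k$ would tend to $0$ in both directions, and~(\ref{star}) would show that the sum is zero.

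Fix a smooth function $\beta$ with compact support, equal to $1$ on $[0,4]$. For a smooth section $\phi$ which is $C^1$-small, let $g_\phi$ be $g$ followed by the diffeomorphism $v\mapsto v+\beta(|v|^2)\phi(\pi(v))$. Any $u\in\cK(g_\phi)$ satisfies $u=\Gamma_gu+\phi$.

\begin{proposition}\label{destroy}
Let $g\in\Diff^r(M)$ have countably many periodic points, let $\delta>0$ and $K=8\eps^2/\delta^2$. Let $\mathcal Z\subseteq\cK(g)$ be a compact set containing no $K$-transverse section. Then there are smooth sections $\phi_j$, with $\|\phi_j\|_r\leq3\delta$ and $\|\phi_j\|_{r-1}\to0$, such that no element of $\mathcal Z$ is a limit, along a subsequence, of sections $u_j\in\cK(g_{\phi_j})$.
\end{proposition}

Oscillating test functions are a standard tool in the spectral theory of weighted composition operators (see \cite{CL99}). Here the dynamics on the perturbed graph is not known at the scale of the oscillations, so phases cannot be matched along an orbit. We use instead a different frequency at each time.

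\begin{proof}
The perturbation will be a sum of finitely many waves with disjoint supports.

\step{Step 1: one wave for each section.}

A \emph{wave} is a triple $(\psi,b,L)$, where $\psi$ is a smooth function on $N$, $b$ is a smooth section with $|d\psi|^r|b|\leq2\delta$, and $L\geq1$. Given $u\in\cK(g)$ and $x\in N$, with orbit $(x_k)$ under $h=\pi\circ g\circ u$, put
\[ \zeta^k_l=d\psi(x_k)\circ F^{k-l}_{x_l}\in T^*_{x_l}N,\qquad1\leq k\leq L,\quad0\leq l\leq L. \]
We say that the wave \emph{detects} $(u,x)$ if the $2L$ covectors $\pm\zeta^k_0$ are distinct and if, for some $\eta\in V_x^*$,
\begin{equation}\label{detect}
\sum_{k=1}^Lk^{2r}|\eta_k(b(x_k))|^2>8\eps^2\sum_{l\in\{0,L\}}|\eta_l|^2\max_{1\leq k\leq L}\frac{k^{2r}}{|\zeta^k_l|^{2r}}.
\end{equation}
This is an open condition on $(u,x)$.

Let $u\in\mathcal Z$, and choose $x,\xi,\eta,L$ which violate~(\ref{star}). After moving them slightly, we can assume that $x$ is not periodic. Choose $\psi$ with $d\psi(x_k)=k\xi_k$ for $1\leq k\leq L$. Choose $b$ supported near these points, with
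\[ |b(x_k)|=\delta|k\xi_k|^{-r},\qquad\eta_k(b(x_k))=|\eta_k|\,|b(x_k)|. \]
Then $\zeta^k_l=k\xi_l$, and~(\ref{detect}) reads $\delta^2\sum a_k^2>8\eps^2(a_0^2+a_L^2)$, which is true.

By compactness, $\mathcal Z$ is a finite union of compact sets $\mathcal Z_\alpha$, with waves $(\psi_\alpha,b_\alpha,L_\alpha)$ and non-empty open sets $W_\alpha\subseteq N$, such that the wave of index $\alpha$ detects every element of $\mathcal Z_\alpha\times W_\alpha$.

\step{Step 2: separating the waves.}

We construct disjoint compact sets $Z_\alpha\subset N$ with the following property: for every $u\in\mathcal Z_\alpha$, there is $x\in W_\alpha$ such that $x_1,\dots,x_{L_\alpha}$ lie in $Z_\alpha$.

The maps $h^{-1}$, for $u\in\cK(g)$, are uniformly Lipschitz. So we can choose an open dense set $O\subseteq N$ of volume so small that $\bigcup_{1\leq k\leq L_\alpha}h^{-k}(O)$ never covers $W_\alpha$. Suppose that the sets of index less than $\alpha$ have been constructed inside $O$, and call $Z$ their union. Let $u\in\mathcal Z_\alpha$. The points $x\in W_\alpha$ such that $x_1,\dots,x_{L_\alpha}$ avoid $Z$ form a non-empty open set. The points such that these iterates lie in $O$ form a dense open set. So for some $x\in W_\alpha$, these iterates have a compact neighbourhood contained in $O\setminus Z$. The same point and the same neighbourhood work for all sections close to $u$. As $\mathcal Z_\alpha$ is compact, we can take for $Z_\alpha$ a finite union of such neighbourhoods.

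Let $\chi_\alpha:N\to[0,1]$ be smooth functions with disjoint supports, equal to $1$ near $Z_\alpha$. We define
\[ \phi_j=j^{-r}\sum_\alpha\chi_\alpha\cos(j\psi_\alpha)\,b_\alpha. \]
The required bounds hold for $j$ large.

\step{Step 3: Fourier coefficients.}

Suppose that $u_j\in\cK(g_{\phi_j})$ tends to $u\in\mathcal Z_\alpha$ along a subsequence. Take $x$ as in Step~2, and drop the index $\alpha$. Put $h_j=\pi\circ g\circ u_j$ and $Q_j=D^ru_j$. The maps $h_j$ tend to $h$ in $C^1$, with bounded second derivatives. We use charts near the points $x_l$, the chart at $x$ being centred at $x$. Let $t_j=j^{-2/3}$, and for $y$ in the unit ball of $\R^n$ put
\[ e_k(y)=\exp\big(-\mathrm i\,j\,\psi(h_j^k(t_jy))\big),\quad1\leq k\leq L. \]
As $jt_j^2\to0$, we have $j\psi(h_j^k(t_jy))=\theta_{j,k}+jt_j\,\zeta^{k,j}(y)+o(1)$, where the $\theta_{j,k}$ are constants and the linear forms $\zeta^{k,j}$ tend to $\zeta^k_0$. Let $\rho$ be a smooth probability density supported in the unit ball. Since $jt_j\to\infty$ and the $\pm\zeta_0^k$ are distinct, the functions $1$, $e_k$ and $\bar e_k$ are asymptotically orthonormal in $L^2(\rho\,dy)$. Along a further subsequence, the limits
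\[ \hat Q^k_l=\lim_j\int Q_j(h_j^l(t_jy))\,e_k(y)\,\rho(y)\,dy,\qquad0\leq l\leq L, \]
exist. They are complex symmetric tensors at $x_l$, and Bessel's inequality gives $\sum_k|\hat Q^k_l|^2\leq\eps^2$.

We claim that $\hat Q^k_l=(\zeta^k_l)^{\otimes r}\otimes v^k_l$ for some $v^k_l$ in the complexification of $V_{x_l}$. Make the change of variables $h_j^l(t_jy)=h_j^l(0)+t_jy'$, which is linear up to $O(t_j)$ in the $C^1$-topology. Up to $o(1)$ and a factor of modulus one, the integral becomes
\[ \int\partial^ru_j(h^l_j(0)+t_jy')\,e^{-\mathrm ijt_j\zeta_j(y')}\,\tilde\rho(y')\,dy', \]
where $\tilde\rho$ is a fixed smooth density and $\zeta_j\to\zeta=\zeta^k_l$. The terms of lower order in $D^ru_j$ have disappeared because they tend to constants. Let $I$ be a list of $r-1$ indices. We test the distributional identity $\partial_a(\partial_b\partial_Iu_j)=\partial_b(\partial_a\partial_Iu_j)$, written in the variable $y'$, against $e^{-\mathrm ijt_j\zeta_j}\tilde\rho$, and we divide by $jt_j$. In the limit, $\zeta_a(\hat Q^k_l)_{bI}=\zeta_b(\hat Q^k_l)_{aI}$. So $\hat Q^k_l$ vanishes when one of its arguments lies in $\ker\zeta$, which is the claim. Bessel's inequality now reads
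\begin{equation}\label{bessel}
\sum_{k=1}^L|\zeta^k_l|^{2r}|v^k_l|^2\leq\eps^2.
\end{equation}

By~(\ref{chain}) and the invariance of $u_j$, we have $Q_j\circ h_j=\Theta(Q_j)+D^r\phi_j\circ h_j$ almost everywhere. We evaluate this at $h_j^{l-1}(t_jy)$, for $1\leq l\leq L$. The affine maps $\Theta$ at these points converge uniformly in $y$ to a single affine map, and
\[ D^r\phi_j(h_j^l(t_jy))=\mathrm{Re}(\mathrm i^r\bar e_l(y))\,(\zeta^l_l)^{\otimes r}\otimes b(x_l)+o(1). \]
Integrating against $e_k\rho$, we find $v^k_l=A_{x_{l-1}}v^k_{l-1}$ for $l\neq k$, and $v^k_k=A_{x_{k-1}}v^k_{k-1}+\frac12\mathrm i^rb(x_k)$. Hence, for any $\eta\in V_x^*$,
\[ \eta_L(v^k_L)-\eta_0(v^k_0)=\tfrac12\mathrm i^r\eta_k(b(x_k)), \]
so that $|\eta_k(b(x_k))|^2\leq8(|\eta_0|^2|v_0^k|^2+|\eta_L|^2|v_L^k|^2)$. We multiply by $k^{2r}$, sum over $k$ and use~(\ref{bessel}). The result contradicts~(\ref{detect}).
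\end{proof}

\paraga \begin{proof}[Proof of Theorem~\ref{suff} and Theorem~\ref{main}]
Any $C^r$-submanifold is sent to a smooth one by a $C^r$-diffeomorphism of $M$ (see \cite{Hir76}, chapter~2), and all our notions are invariant under $C^r$-conjugacy. So any given invariant submanifold can be taken as the zero section of $V$.

\step{Step 1: the conditions are sufficient.}

If $N$ is not persistent, there are an open neighbourhood $\mathcal N$ of $N$ and a sequence $g_j\to f$ such that no $g_j$ has an invariant submanifold in $\mathcal N$. Under the condition of either theorem, there is an $r$-normally transverse $N'\in\mathcal N$ whose marking is continued along a subsequence. We apply Proposition~\ref{exist} with $N'$ as zero section, $u_0=0$ and $\sigma$ small. It gives $g_j$-invariant submanifolds in $\mathcal N$, which is a contradiction.

\step{Step 2: the conditions are necessary.}

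We start with a remark. Let $g_j\to f$, and let $g_j$-invariant sections $u_j$ tend, in $C^1$ and in $C^{r-1}$, to an $r$-normally transverse section $u_0$. The exceptional points of $u_0$ are hyperbolic for $h_0$, so they have continuations as periodic points of $h_j$. The jets of $u_j$ at these points continue the marking of $u_0$. With $u_0=0$, this completes the proof of Theorem~\ref{suff}.

Now let $r\geq2$, let $N$ be persistent, and let $\mathcal N$ be a neighbourhood of $N$. Choose $\eps\leq1$ such that $\mathcal N$ contains all $C^r$-sections with $\|u\|_r\leq2\eps$. By persistence, there are $\delta>0$ and an open neighbourhood $\mathcal U$ of $f$ such that $\cK(g_\phi)$ is non-empty for $g\in\mathcal U$ and $\|\phi\|_r\leq3\delta$. Let $K=8\eps^2/\delta^2$.

If $g\in\mathcal U$ has countably many periodic points, then $\cK(g)$ contains a $K$-transverse section. Otherwise Proposition~\ref{destroy} would apply to $\mathcal Z=\cK(g)$, whereas sections $u_j\in\cK(g_{\phi_j})$ exist and accumulate on $\cK(g)$. Such diffeomorphisms are dense, and $K$-transversality passes to limits. So $\cK(g)$ contains a $K$-transverse section for every $g\in\mathcal U$.

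Let $g_j\to f$ be any sequence, and choose $K$-transverse sections $u_j\in\cK(g_j)$. A subsequence converges to some $u_0\in\cK(f)$, which is $K$-transverse, hence $r$-normally transverse. By the remark, its marking $\fm$ is continued along this subsequence.

It remains to replace $u_0$ by a section of class $C^r$. We apply Proposition~\ref{exist} to $u_0$, with the constant sequences $f$ and $\fm$, and with $\sigma=\eps$. We get $f$-invariant $C^r$-sections $u\in\mathcal N$, arbitrarily $C^1$-close to $u_0$, which have the jets $\fm$. By Lemma~\ref{dual} they are $r$-normally transverse. The exceptional points of $u_0$ are exceptional for $u$, as the tangent spaces there are the same. By Lemma~\ref{partition}, $u$ has no other exceptional point. So the marking of $u$ is $\fm$, and Theorem~\ref{main} is proved.
\end{proof}

\paraga \begin{proof}[Proof of Theorem~\ref{generic}]
Every $C^r$-submanifold is the graph of a section with $\|u\|_r<1$, in a suitable tubular neighbourhood of a smooth submanifold. The graphs of this kind form an open set, and the space of $C^r$-submanifolds is second countable. So countably many tubular neighbourhoods are enough. Fix one of them, take $\eps=1$, and let $\mathcal G$ be the set of $g\in\Diff^r(M)$ such that every element of $\cK(g)$ is $r$-normally transverse.

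By Lemma~\ref{dual}, a limit of sections which are not normally transverse is not normally transverse. So $\mathcal G$ is open. Let $g$ have countably many periodic points, and let $\mathcal Z\subseteq\cK(g)$ be the compact set of sections which are not normally transverse. For any $\delta>0$, Proposition~\ref{destroy} provides sections $\phi_j$, and $g_{\phi_j}\to g$ in the $C^1$-topology. If infinitely many $g_{\phi_j}$ were outside $\mathcal G$, their non-transverse invariant sections would accumulate on $\mathcal Z$, which is excluded. As $\delta$ is arbitrary, $\mathcal G$ is dense.

Non-resonance is generic too. Indeed, the periodic orbits of bounded period of a Kupka--Smale diffeomorphism are finite in number, and their derivatives can be perturbed independently. Together with Theorem~\ref{suff}, this proves the first assertion.

Suppose that $f$ is $r$-normally transverse at $N$ and that $f_{|N}$ is chain recurrent. There is no sink and no source, so $\omega=1$ in~(\ref{part}), and $|\eta|\leq\sum c_k|\eta_k|$ for every $\eta$. Hence the dual of $A$ has no non-zero bounded orbit. By Selgrade's theorem, $A$ has a hyperbolic splitting $\nu^s\oplus\nu^u$. We saw in the proof of Lemma~\ref{partition} that $v^+$ and $v^-$ are contracted in the future and in the past respectively, so they are the components of $v$ in this splitting. Then~(\ref{block}) gives uniform domination at order $r$, and by interpolation at every order between $0$ and $r$. Domination at order $1$ allows us to lift $\nu^s$ and $\nu^u$ to invariant subbundles of $TM_{|N}$. So $N$ is $r$-normally hyperbolic. Such submanifolds are isolated among the invariant ones, in a second countable space, so they are at most countable.
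\end{proof}

\paraga \begin{proof}[Proof of Theorem~\ref{fol}]
It is enough to treat a sequence $g=g_j\to f$, for $j$ large. We keep the notation of the proof of Proposition~\ref{exist}.

\step{Step 1: existence.}

Let $\pi:V\to M$ be the bundle orthogonal to $T\mathcal F$. Over each plaque, the exponential map defines a tubular neighbourhood. So for $v\in V$ near the zero section, there is a unique vector $G(v)\in V$ near the zero section, based in the plaque of $f(\pi(v))$, such that $\exp G(v)=g(\exp v)$. Since $\mathcal F$ is smooth, $G$ is of class $C^r$ and depends continuously on $g$. For $g=f$, it preserves the zero section and its normal action is $A$.

Let $X$ be the space of sections of $V$ whose restrictions to the leaves have uniformly bounded norms $\|\cdot\|_r$. No transverse regularity is required, and $D$ is now the derivative along the leaves. We replace $g$ by $G$, and we take $\hat u=0$, $\eps=0$, $\ell=1$, $\omega=1$ and $\sigma\leq\gamma$. The partition of unity argument of Lemma~\ref{partition}, applied to the decomposition given by the hypothesis, provides endomorphisms $\Pi_k$ satisfying~(\ref{part}).

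For $(w,z)\in\mathcal W$, the map $h=\pi\circ G\circ w$ is uniformly Lipschitz-close to $f$ on each leaf. So it is a bi-Lipschitz homeomorphism of this leaf onto its image by $f$. The estimates~(\ref{EJ}), (\ref{Rweak}) and~(\ref{Rtop}) only involve derivatives along the leaves, so $\Psi(\mathcal W)\subseteq\mathcal W$ as before. The set $\mathcal W$ is compact for pointwise convergence. On $\mathcal W$, this is the same as uniform convergence on the compact subsets of each leaf, so $\Psi$ is continuous. We obtain a fixed point:
\[ w=Jz,\qquad z=Ez+R. \]
Then $G\circ w=w\circ h$, so $H=\exp\circ\,w$ satisfies $g\circ H=H\circ h$.

\step{Step 2: continuity and smoothness.}

We embed $V$ isometrically in a trivial bundle, so that sections become vector-valued functions. We have $R(h(x))=\varrho(w(x))$, where $\varrho(v)=G(v)-\tilde A(\pi(v),\pi(G(v)))v$. For $g=f$, the function $\varrho$ vanishes on the zero section, and its vertical derivative there is $O(\gamma)$. Since $\|w\|=o(1)$, it follows that
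\begin{equation}\label{Rlip}
|R(h(x))-R(h(x'))|\leq O(\gamma)\big(|w(x)-w(x')|+d(x,x')\big).
\end{equation}

Put $\osc(y)=\limsup_{d(x,x')\to0}|y(x)-y(x')|$. When $d(x,x')\to0$, the plaque of $h(x')$ approaches that of $h(x)$, because $h$ and $f$ act in the same way on plaques. Moreover the distance from $h(x)$ to $h(x')$ is asymptotically $O(\osc(w))$. As $h$ is bi-Lipschitz along the leaves, both statements extend to $h^{-1}$, and then to any fixed iterate of $h$. So a function $y$ which is $O(\gamma)$-Lipschitz along the leaves satisfies
\[ \osc(y\circ h^k)\leq\osc(y)+O(\gamma)\osc(w). \]
With~(\ref{Rlip}), this gives $\osc(R)\leq O(\gamma)\osc(w)$. Next, each term of $Ez$ or $Jz$ is the product of some $z\circ h^k$, which is $o(1)$, by a fixed smooth function of a finite segment of the orbit under $h$. So the inequalities~(\ref{semi}) hold with $\osc$ in place of $[\cdot]$, and $w$ and $z$ are continuous.

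It follows that $h$ is a homeomorphism. By interpolation, the derivatives of $w$ and $z$ along the leaves are continuous on $M$ up to order $r-1$. Step~4 of Proposition~\ref{exist}, with tensor fields continuous on $M$, then shows that $D^rw$ is continuous.

\step{Step 3: injectivity.}

We use the idea of Robbin's dynamical distance. Suppose that $H(x)=H(x')$, and put $x_k=h^k(x)$ and $x'_k=h^k(x')$. Then $H(x_k)=H(x'_k)$ for all $k\in\Z$. Let
\[ \Delta=\sup_kd(x_k,x'_k),\qquad\langle y\rangle=\sup_k|y(x_k)-y(x'_k)|. \]
Since $\exp w(x_k)=\exp w(x'_k)$ and $\|w\|=o(1)$, we have $\Delta=O(\langle w\rangle)$. So~(\ref{Rlip}) gives $\langle R\rangle\leq O(\gamma)\langle w\rangle$. The description of the terms of $Ez$ and $Jz$ in Step~2 gives
\[ \langle Ez\rangle\leq\tfrac14\langle z\rangle+o(1)\Delta,\qquad\langle Jz\rangle\leq C\langle z\rangle+o(1)\Delta. \]
So~(\ref{semi}) holds for $\langle\cdot\rangle$ too. Hence $\langle w\rangle=0$, $\Delta=0$ and $x=x'$.

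The map $H$ is continuous, injective and homotopic to the identity, so it is a homeomorphism, and $H^{-1}gH=h$. Finally $\|w\|_r\leq\sigma$ for $j$ large, where $\sigma$ is arbitrarily small.
\end{proof}

\end{document}
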